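\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\V{{\mathbb V}}
\def\Zl{{\Z_\ell}}
\def\Ql{{\Q_\ell}}
\def\QZ{{\Q_\ell/\Z_\ell}}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\G{\Gamma}
\def\Sp{{\mathrm{Sp}}}
\def\GL{{\mathrm{GL}}}
\def\Or{{\mathrm{O}}}
\def\nr{\mathrm{nr}}
\def\reg{\mathrm{reg}}
\def\et{\mathrm{\acute{e}t}}
\newcommand\CH{\operatorname{CH}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Griff{\operatorname{Griff}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\theoremstyle{definition}
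\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[One-cycles on abelian threefolds]{One-cycles on abelian threefolds over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and let $\ell\neq p$ be a prime. We show that $H^3_\nr(A,\QZ(2))$ vanishes for every abelian threefold $A$ over $\bar\F_p$, and that the $\ell$-adic Abel--Jacobi map for one-cycles on $A$ is an isomorphism. For odd $\ell$, we prove the same vanishing, and the strong integral Tate conjecture for one-cycles, for every principally polarized abelian threefold over a finite field of characteristic $p$. This extends work of Schoen and of Scavia and Suzuki on the cube of the Fermat cubic curve.
\end{abstract}

\tableofcontents

\section{Introduction}
Suppose that $X$ is a smooth projective threefold over a finite field $F$ of characteristic $p$, and that $\ell\neq p$ is a prime. Set $k=\bar\F_p$ and $\bar X=X\otimes_Fk$. The Hochschild--Serre spectral sequence gives an exact sequence
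\begin{equation}\label{eq:HS}
0\to H^1\big(F,H^3(\bar X,\Zl(2))\big)\to H^4(X,\Zl(2))\to H^4(\bar X,\Zl(2))^{G_F}\to 0 .
\end{equation}
Every one-cycle on $X$ has a class in the middle group. The strong integral Tate conjecture for one-cycles asserts that these classes generate it over $\Zl$. The class of a homologically trivial cycle lies in the finite group on the left, and letting $F$ grow we obtain the $\ell$-adic Abel--Jacobi map
$$\CH^2_{\hom}(\bar X)\otimes\Zl\to H^3(\bar X,\Zl(2))\otimes\QZ .$$
The torsion of the cokernel of the cycle map is a quotient of the unramified cohomology group $H^3_\nr(X,\QZ(2))$. Colliot-Th\'el\`ene and Kahn asked in \cite[Question 5.4]{CTK} whether this group is zero for all threefolds over finite fields.

The answer is positive for several classes of uniruled threefolds \cite{PS,Tian}. Schoen proved in \cite{Sch99} that, for odd $p$, the Tate conjecture implies the surjectivity of the Abel--Jacobi map for almost all $\ell$, and he obtained unconditional results for certain special threefolds \cite{Sch95,Sch99}. For an abelian threefold, Kahn \cite{Kahn} proved that $H^3_\nr$ is finite over each finite field, and Totaro \cite{Tot21} proved that the integral Tate classes in $H^4(\bar X,\Zl(2))$ are algebraic over $k$. These two results do not control the left-hand term of (\ref{eq:HS}), whose order is unbounded as $F$ grows. Recently Scavia and Suzuki \cite{SS} proved that $H^3_\nr(E^3,\QZ(2))=0$ for the Fermat cubic curve $E$ over a finite field, where $p\neq3$, and $\ell>3$ if $p\equiv1\bmod 3$. In this paper we treat arbitrary abelian threefolds, including the simple ones. We assume throughout that $p$ is odd.

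\begin{bigtheorem}\label{thm:closure}
Let $A$ be an abelian threefold over $\bar\F_p$. For every prime $\ell\neq p$, the Abel--Jacobi map
$$\CH^2_{\hom}(A)\otimes\Zl\to H^3(A,\QZ(2))$$
is an isomorphism, and $H^3_\nr(A,\QZ(2))=0$.
\end{bigtheorem}

In general, vanishing over $\bar\F_p$ does not imply vanishing over any finite field of definition; examples are given in \cite{SS}. Over finite fields we prove the following.

\begin{bigtheorem}\label{thm:finite}
Let $A$ be an abelian threefold over a finite field of characteristic $p$, and suppose that $\bar A$ has a polarization of degree $d^2$. If $\ell\nmid 2p$, then $H^3_\nr(A,\QZ(2))$ is killed by $d$. If $\ell\nmid 2pd$, then this group is zero and the cycle map
$$\CH^2(A)\otimes\Zl\to H^4(A,\Zl(2))$$
is an isomorphism.
\end{bigtheorem}

In particular, the last assertion holds at all odd $\ell\neq p$ for the Jacobian of every curve of genus $3$. Our method does not decide the vanishing over a finite field when $\ell$ divides $2d$.

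\begin{bigcorollary}\label{cor:main}
Let $A$ be an abelian threefold over $\bar\F_p$ with Picard number $\rho$, and let $\ell\neq p$.
\begin{enumerate}
\item The group $\CH^2(A)\otimes\Zl$ is isomorphic to $\Z_\ell^{\rho}\oplus(\QZ)^{20}$.
\item Every class in $H^3(A,\Z/\ell^n)$ vanishes on a dense open subset of $A$.
\item The group $\Griff^2(A)\otimes\Zl$ is divisible. It is infinite if the $p$-rank of $A$ is at least $2$.
\end{enumerate}
\end{bigcorollary}

In characteristic zero the situation is different. Building on the work of Bloch and Esnault \cite{BE}, Totaro \cite{Tot16} showed that $\CH^2/\ell$ is infinite for a very general principally polarized complex abelian threefold and every $\ell$.

The proofs use three tools. The first is Schoen's method \cite{Sch95,Sch99} of producing cycles from Tate classes in the closed fibers of a family of surfaces by the Chebotarev density theorem. We use it in a dual form, as Scavia and Suzuki do. The method needs a family for which the relevant Tate classes are known to be algebraic. Ours is the map $\Sym^3D\to\Pic^3E$, where $D$ is a curve of genus $4$ in the abelian threefold and $D\to E$ is a double cover of a curve of genus $1$. Its vanishing cohomology comes from K3 surfaces, namely from double planes branched along six lines.

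The second tool is the specialization theory of the tame fundamental group \cite[Expos\'e XIII]{SGA1}. The method requires that $H^3(A)$ be detected on the kernel of the monodromy representation of the family. We prove this for the Jacobian of the generic curve of genus $3$, where it follows from the fact that $\Sp_6$ is larger than $\Or_6$, and then specialize. The third tool is Chai's theorem \cite{Chai} on the monodromy of Hecke orbits. It allows us to move any non-supersingular principally polarized threefold, by an isogeny of $2$-power degree, into the open set on which the specialization argument applies.

\section{Cycle Classes over Finite Fields}
The absolute Galois group of a field $K$ is denoted by $G_K$. Finite fields are subfields of $k$. A cohomology class is called \emph{algebraic} if it is a $\Zl$-linear combination of classes of cycles defined over the ground field.

If $S$ is smooth and projective over a finite field, the cokernel of $\Pic(S)\otimes\Zl\to H^2(S,\Zl(1))$ is the Tate module of the Brauer group, and so it is torsion free. The kernel of $H^2(S,\Zl(1))\to H^2(\bar S,\Ql(1))$ is finite. Hence a class in $H^2(S,\Zl(1))$ is algebraic as soon as its image in $H^2(\bar S,\Ql(1))$ is a $\Ql$-linear combination of classes of divisors on $S$. By Tate's theorem \cite{Tate}, every class is algebraic when $S$ is an abelian variety.

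\begin{proposition}[{\cite{Kahn}, \cite[\S\S1--3]{CTK}}]\label{prop:kahn}
For an abelian threefold $A$ over a finite field $F$, there is an exact sequence, compatible with extensions of $F$,
$$0\to\CH^2(A)\otimes\Zl\to H^4(A,\Zl(2))\to H^3_\nr(A,\QZ(2))\to0 .$$
\end{proposition}

\begin{proof}
We recall how this follows from the references. By \cite[\S1]{CTK}, there is such a sequence with middle term $H^4_\et(A,\Z(2))\otimes\Zl$. By \cite[\S2]{CTK}, the natural map from this group to $H^4(A,\Zl(2))$ has divisible kernel and torsion free cokernel. Tate's theorem and the hard Lefschetz theorem give the Tate conjecture for $A$ in every codimension. So the cokernel is zero, and $A$ belongs to the class $B_{\mathrm{Tate}}(F)$ of \cite{Kahn}. For varieties in this class, $\CH^2\otimes\Zl$ is finitely generated over $\Zl$ and $H^3_\nr$ is finite. So the kernel is zero as well.
\end{proof}

Poincar\'e duality over $F$ is a perfect pairing
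$$H^3(A,\QZ(1))\times H^4(A,\Zl(2))\to\QZ .$$
For $\alpha\in H^3(A,\QZ(1))$, denote its image in $H^3(\bar A,\QZ(1))$ by $\bar\alpha$. The class $\alpha$ is orthogonal to the left-hand term of (\ref{eq:HS}) if and only if $\bar\alpha=0$.

\begin{definition}
A class $\alpha\in H^3(A,\QZ(1))$ is \emph{null} if it is orthogonal to all algebraic classes. An abelian threefold over $k$ has \emph{property $(P_m)$} if $\ell^m\bar\alpha=0$ for every null class $\alpha$ on every model of it over a finite field.
\end{definition}

The norm of a cycle is a cycle, so a null class remains null over a finite extension. It is therefore enough to verify $(P_m)$ for the base changes of one model.

\begin{lemma}\label{lem:isogeny}
Let $A$ and $A'$ be abelian threefolds over $k$.
\begin{enumerate}
\item Suppose that there is an isogeny between $A$ and $A'$, in either direction, whose degree has $\ell$-adic valuation $t$. If $A'$ has $(P_m)$, then $A$ has $(P_{m+t})$.
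\item If $A$ is supersingular, then it has $(P_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pullback and pushforward along an isogeny are adjoint to each other and preserve algebraic classes. Hence they preserve null classes. Their composite, in either order, acts on geometric cohomology as multiplication by the degree. This proves (1).

For (2), take a model $A_0$ over a field $F$ so large that $G_F$ acts trivially on $H^2(A,\Zl(1))$. The cup product $H^1\otimes H^2\to H^3$ is surjective on $A$, and $H^1(F,-)$ is right exact. So the map
$$H^1\big(F,H^1(A,\Zl(1))\big)\otimes H^2(A,\Zl(1))\to H^1\big(F,H^3(A,\Zl(2))\big)$$
is surjective. Its target is thus spanned by products of two elements of $H^2(A_0,\Zl(1))$, and these products are algebraic.
\end{proof}

The Griffiths groups of supersingular abelian varieties were studied by Gordon and Joshi in \cite{GJ}.

\section{Tate Classes in a Family of Surfaces}\label{sec:chebotarev}
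This section contains a variant of the criteria of Schoen \cite[\S\S2--3]{Sch99} and of Scavia and Suzuki \cite{SS}. The identity (\ref{eq:pairing}) below corresponds to the formula on which the proof in \cite{SS} rests. We work with the $\ell$-adic monodromy rather than its reduction modulo $\ell$, so that the criterion also applies with rational coefficients.

Suppose that we are given:
\begin{itemize}
\item an abelian threefold $A$ and a smooth geometrically connected curve $U$ over a finite field $F$;
\item a smooth projective family of surfaces $f:S\to U$ and a morphism $\phi:S\to A$;
\item a torsion free lisse $\Zl$-sheaf $\V$ on $U$, with geometric stalk $V$, and a morphism $\beta:Rf_*\Zl(1)\to\V[-2]$ in $D^b_c(U,\Zl)$.
\end{itemize}
By Poincar\'e duality, $\beta$ has a transpose $\beta^t:\V^\vee[-2]\to Rf_*\Zl(1)$. For $M=\Zl$, $\F_\ell$, $\Ql$ or $\QZ$, set
$$c=\beta\circ\phi^*:H^3(A,M(1))\to H^1(U,\V\otimes M),$$
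and use the same letter for the corresponding map over $k$. Denote by $N$ the kernel of $\pi_1(\bar U)\to\GL(V)$. Restricting cocycles to $N$ gives a homomorphism
$$\tau_M:H^3(\bar A,M(1))\to\Hom(N,V\otimes M).$$

\begin{proposition}\label{prop:criterion}
Let $\Lambda$ be $\F_\ell$ or $\Ql$. Assume the following.
\begin{enumerate}
\item The space $V\otimes\Ql$ has even dimension and carries a nondegenerate $\pi_1(U)$-invariant quadratic form, and some element of $\pi_1(\bar U)$ acts on it with determinant $-1$.
\item For every point $x$ of $U$ with values in a finite field, $\beta^t$ takes the Frobenius invariants of $\V^\vee_{\bar x}$ into the $\Ql$-span of the classes of divisors on $S_x$ in $H^2(\bar S_x,\Ql(1))$.
\item The representation $V\otimes\Lambda$ of $\pi_1(\bar U)$ is irreducible.
\item The map $\tau_\Lambda$ is injective.
\end{enumerate}
Then $\bar A$ has property $(P_m)$ for some $m$. If $\Lambda=\F_\ell$, it has property $(P_0)$.
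\end{proposition}

\begin{proof}
We first choose two constants that depend only on the data over $k$.

There is an $s\geq0$ such that every $\pi_1(\bar U)$-stable submodule of $V^\vee$ not contained in $\ell V^\vee$ contains $\ell^sV^\vee$. If $\Lambda=\F_\ell$, then $s=0$ works, by (3) and Nakayama's lemma. If $\Lambda=\Ql$, the stable submodule generated by a vector $v\notin\ell V^\vee$ is open by (3). It is a locally constant function of $v$ by Nakayama's lemma, and such vectors form a compact set. So $s$ exists.

Next set $H=H^3(\bar A,\Zl(1))$. The cohomology of $\bar A$ is torsion free, so $H^3(\bar A,M(1))=H\otimes M$. Let $L\subset H^\vee$ be the submodule spanned by the functionals $h\mapsto\langle\tau_{\Zl}(h)(\nu),v\rangle$, where $\nu\in N$ and $v\in V^\vee$. Then $\ker\tau_M=\Hom(H^\vee/L,M)$. By (4), the group $H^\vee/L$ is finite, and it is zero if $\Lambda=\F_\ell$. Hence $\ker\tau_{\QZ}$ is killed by some $\ell^t$, with $t=0$ if $\Lambda=\F_\ell$.

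Now replace $F$ by any finite extension, and let $\alpha$ be a null class on $A$. Set $\Pi=\pi_1(U)$, and represent $c(\alpha)$ by a locally constant cocycle $z:\Pi\to V\otimes\QZ$. Suppose that $g\in\Pi$ is a Frobenius element at a closed point $x$, and that $v\in V^\vee$ is fixed by $g$. Then $v$ defines a class $\beta^t(v)\in H^2(S_x,\Zl(1))$, which is algebraic by (2). By the definition of the transpose,
\begin{equation}\label{eq:pairing}
\langle z(g),v\rangle=\pm\int_{S_x}\phi^*\alpha\cup\beta^t(v),
\end{equation}
where the integral is the trace map $H^5(S_x,\QZ(2))\to H^1(x,\QZ)=\QZ$. By the projection formula, the integral is the pairing of $\alpha$ with the algebraic class $\phi_*\beta^t(v)$. So it is zero.

The rank of $(V^\vee)^g$ is an upper semicontinuous function of $g\in\Pi$. Denote by $\Pi^\reg$ the set of points near which it is constant. This set is open and dense, and it is stable under conjugation and under multiplication by $N$. The kernel of a matrix of constant rank varies continuously, so for each $n$ the image of $(V^\vee)^g$ in $V^\vee/\ell^n$ is locally constant on $\Pi^\reg$. Frobenius elements are dense in $\Pi$ by the Chebotarev density theorem. It follows that
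$$\langle z(g),v\rangle=0\quad\text{for all }g\in\Pi^\reg\text{ and }v\in(V^\vee)^g .$$
Apply this to $g$ and to $\nu g$, where $\nu\in N$. Since $z(\nu g)=z(\nu)+z(g)$, we find that $z(\nu)$ is orthogonal to the $\Pi$-stable submodule
$$V_0=\sum_{g\in\Pi^\reg}(V^\vee)^g .$$

By (1), the elements of determinant $-1$ form a nonempty open subset of $\Pi$, which therefore meets $\Pi^\reg$. An orthogonal transformation of determinant $-1$ in even dimension has the eigenvalue $1$. As $(V^\vee)^g$ is saturated, $V_0$ is not contained in $\ell V^\vee$. Thus $V_0\supset\ell^sV^\vee$. This gives $\tau_{\QZ}(\ell^s\bar\alpha)=0$, and so $\ell^{s+t}\bar\alpha=0$.
\end{proof}

\section{The Symmetric Cube of a Bielliptic Curve}\label{sec:cube}
For the rest of the paper, set
$$(R,\Lambda)=(\Zl,\F_\ell)\ \text{ if $\ell$ is odd},\qquad (R,\Lambda)=(\Q_2,\Q_2)\ \text{ if $\ell=2$}.$$
In both cases $2$ is invertible in $R$.

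\subsection{A fibration over a curve of genus one}
Suppose that $D$ is a smooth projective curve of genus $4$ over a field $K$ of characteristic $p$, with an involution $\sigma$ whose quotient $\varpi:D\to E$ has genus $1$. Denote the ramification points by $r_1,\dots,r_6\in D(\bar K)$ and their images by $p_1,\dots,p_6$. Set $B=\Pic^3E$. For each subset $I\subset\{1,\dots,6\}$ with three elements, let $b_I\in B(\bar K)$ be the class of $\sum_{i\in I}p_i$. In this section we assume that \emph{the twenty points $b_I$ are distinct}. Denote their complement by $j:U\to B$.

The group $G=\{\pm1\}^3\rtimes S_3$ acts on $D^3$, with the three signs acting through the involutions $\sigma_1,\sigma_2,\sigma_3$ of the factors. Let $\epsilon:G\to\{\pm1\}$ be the product of the three signs; it is trivial on $S_3$. We have morphisms
$$D^3\to X=\Sym^3D\to Y=D^3/\ker\epsilon\to P=\Sym^3E\overset{h}\longrightarrow B,$$
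where $h$ is a $\P^2$-bundle. Denote the composite $D^3\to P$ by $q$ and the composite $X\to B$ by $f$. An element of $G$ that fixes a point of $(D-\{r_1,\dots,r_6\})^3$ lies in $\ker\epsilon$, whereas $\epsilon(\sigma_i)=-1$. Hence $Y\to P$ is a double cover whose branch divisor is
$$\Delta=\Delta_1+\dots+\Delta_6,\qquad\Delta_i=p_i+\Sym^2E .$$
The complement $P-\Delta=\Sym^3(E-\{p_1,\dots,p_6\})$ is smooth and affine.

The geometric fiber of $h$ over $b$ is the linear system $|b|$. The divisors $\Delta_i$ meet it in six distinct lines. The three lines indexed by $I$ are concurrent if and only if $b=b_I$. So the lines are in general position if $b\in U$, and they have exactly one triple point otherwise.

\begin{lemma}\label{lem:lefschetz}
The morphism $f$ is smooth over $U$. Its fiber over $b_I$ has exactly one singular point, which is an ordinary double point.
\end{lemma}

\begin{proof}
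We work over $\bar K$. Let $\omega$ be a nonzero regular differential on $E$. The cotangent space of $X$ at a divisor $Z$ is $H^0(\Omega_D|_Z)$, and $df$ at $Z$ is given by the restriction of $\varpi^*\omega$ to $Z$. The divisor of $\varpi^*\omega$ is $r_1+\dots+r_6$. So the critical points of $f$ are the twenty divisors $\sum_{i\in I}r_i$. Near such a point, $X$ is \'etale locally $D^3$ and $f$ is $\varpi(x_1)+\varpi(x_2)+\varpi(x_3)$. Its Hessian is diagonal and nondegenerate.
\end{proof}

\subsection{A local system of rank six}
The direct image of $R(1)$ from $X$ to $P$ is $(q_*R(1))^{S_3}$. The idempotent
$$e=\tfrac18(1-\sigma_1)(1-\sigma_2)(1-\sigma_3)$$
commutes with $S_3$, so it cuts out a direct summand $\cL$ of this sheaf. The sheaf $\cL$ is also the anti-invariant part of the direct image of $R(1)$ from $Y$. It is zero on $\Delta$, and it is lisse of rank one on $P-\Delta$ with local monodromy $-1$ along each $\Delta_i$. Set
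$$\cV=R^2h_*\cL,\qquad\V=\cV|_U,$$
and denote a geometric stalk of $\V$ by $V$. A subscript $\Lambda$ denotes the tensor product with $\Lambda$ over $R$.

\begin{proposition}\label{prop:local system}
With notation as above:
\begin{enumerate}
\item We have $Rh_*\cL=\cV[-2]$. The sheaf $\V$ is lisse and free of rank $6$, and it has a perfect symmetric pairing with values in $R$.
\item The geometric inertia group at $b_I$ acts on $V$ through a group of order $2$ generated by a reflection, and $\cV_\Lambda=j_*\V_\Lambda$.
\item No nonzero $\pi_1(U_{\bar K})$-submodule of $V_\Lambda$ is fixed pointwise by all inertia groups.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T$ be the complement of the six lines in a geometric fiber $|b|$. After blowing up the triple point, if there is one, $T$ is the complement of a normal crossing divisor. The monodromy of $\cL$ along each component is $-1$; for the exceptional curve it is $(-1)^3$. Hence $H^\bullet_c(T,\cL)=H^\bullet(T,\cL)$, and the same holds for $\cL_\Lambda$. Since $T$ is smooth and affine, Artin's vanishing theorem and duality show that the cohomology of $\cL_\Lambda$ is concentrated in degree $2$. So the cohomology of $\cL$ is concentrated in degree $2$ and is free. Its rank is the Euler characteristic of $T$, which is $6$ for $b\in U$ and $5$ for $b=b_I$. As $\cL^{\otimes2}=R(2)$ on $P-\Delta$, Poincar\'e duality gives the pairing. The sheaf $\cV$ is a direct summand of $R^2f_*R(1)$, so $\V$ is lisse. This proves (1).

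By Lemma \ref{lem:lefschetz} and the Picard--Lefschetz formula \cite[Expos\'e XV]{SGA7}, the inertia group at $b_I$ acts on $H^2$ of the geometric generic fiber of $f$ through a group of order $2$, and specialization identifies $H^2$ of the singular fiber with the invariants. Passing to the direct summand, the invariants in $V$ are $\cV_{b_I}$, which has rank $5$. So the generator acts on $V$ as a reflection. Since $2$ is invertible, taking invariants commutes with tensoring with $\Lambda$. This proves (2).

A submodule as in (3) defines a lisse sheaf $\cW$ on $B_{\bar K}$ with a nonzero map to $j_*\V_\Lambda=\cV_\Lambda$. But
$$H^0(B_{\bar K},\cV_\Lambda\otimes\cW^\vee)=H^2_c\big((P-\Delta)_{\bar K},\cL_\Lambda\otimes h^*\cW^\vee\big)=0,$$
because $P-\Delta$ is a smooth affine threefold.
\end{proof}

Denote by $\beta:Rf_*R(1)|_U\to\V[-2]$ the projection given by $e$, and by $\beta^t$ its transpose.

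\begin{proposition}\label{prop:tate}
Suppose that $K$ is finite and that $x\in U(K)$. Then $\beta^t$ takes the Frobenius invariants of $\V^\vee_{\bar x}$ into the $\Ql$-span of the classes of divisors on $X_x$.
\end{proposition}

\begin{proof}
The cup product on $H^2$ of a fiber of $D^3\to B$ is $G$-invariant. So $e$ is self-adjoint on $H^2(\bar X_x,\Ql(1))$, and the image of $\beta^t$ lies in the image of $e$. This is the anti-invariant part of $H^2(\bar Y_x,\Ql(1))$, embedded by pullback.

The surface $Y_x$ is a double plane branched along six lines in general position. It has fifteen nodes, and its minimal resolution is a K3 surface. The Tate conjecture holds for K3 surfaces in odd characteristic \cite{MP}; the case of elliptic K3 surfaces goes back to \cite{ASD}. Since $Y_x$ has only nodes, it follows that the Frobenius invariants of $H^2(\bar Y_x,\Ql(1))$ are spanned by classes of line bundles on $Y_x$. Pull these back to $X_x$.
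\end{proof}

\subsection{Maps to an abelian threefold}
Suppose that $u:D\to A$ is a morphism to an abelian threefold such that
\begin{equation}\label{eq:prym}
u^*:H^1(A_{\bar K},R)\to H^1(D_{\bar K},R)\ \text{ is an isomorphism onto }H^1(D_{\bar K},R)^{\sigma=-1}.
\end{equation}
Define $\phi:X\to A$ by $\phi(x_1+x_2+x_3)=u(x_1)+u(x_2)+u(x_3)$.

\begin{proposition}\label{prop:injective}
The map $c=\beta\circ\phi^*:H^3(A_{\bar K},\Lambda(1))\to H^1(U_{\bar K},\V_\Lambda)$ is injective.
\end{proposition}

\begin{proof}
We work over $\bar K$. The map factors as
$$H^3(A,\Lambda(1))\to H^3(P,\cL_\Lambda)=H^1(B,j_*\V_\Lambda)\to H^1(U,\V_\Lambda).$$
The last arrow is injective by the Leray spectral sequence for $j$. Compose the first arrow with the natural map $H^3(P,\cL_\Lambda)\to H^3(D^3,\Lambda(1))$. The result is pullback to $D^3$ followed by $e$. On the cohomology of $D^3$, the idempotent $e$ projects onto the K\"unneth component $(H^1(D,\Lambda)^{\sigma=-1})^{\otimes3}$. So, omitting the twist, the composite is
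$$y_1\wedge y_2\wedge y_3\mapsto\sum_{w\in S_3}\operatorname{sgn}(w)\,u^*y_{w(1)}\otimes u^*y_{w(2)}\otimes u^*y_{w(3)} .$$
Antisymmetrization embeds the exterior cube in the tensor cube over any field, including $\F_3$. The claim now follows from (\ref{eq:prym}).
\end{proof}

As in Section \ref{sec:chebotarev}, we denote by $\tau_\Lambda$ the composite of $c$ with restriction to the kernel of $\pi_1(U_{\bar K})\to\GL(V)$.

\section{Bielliptic Curves in Abelian Threefolds}\label{sec:bielliptic}
Over the complex numbers, the relation between bielliptic curves of genus $4$ and abelian threefolds is well known; see for instance \cite{BCV}. We need an explicit construction in odd characteristic, together with a criterion for it to be nondegenerate.

Suppose that $C$ is a non-hyperelliptic curve of genus $3$ over an algebraically closed field of characteristic $p$. Denote its Jacobian by $J$, its canonical class by $\omega_C$, and the theta divisor by $\Theta\subset\Pic^2C$. Fix a point $\eta\in J$ of order $2$. Since $C$ is not hyperelliptic, $\eta$ is not the difference of two points of $C$. Consider the condition
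\begin{equation}\label{eq:star}
\text{there is no }\xi\in\Theta\text{ with }2\xi=\omega_C+\eta .
\end{equation}
The commuting involutions $t:\xi\mapsto\xi+\eta$ and $\iota:\xi\mapsto\omega_C-\xi$ act on the scheme $Z=\Theta\cap(\Theta+\eta)$. Set
$$D=Z/\langle t\rangle,\qquad A=J/\langle\eta\rangle,$$
and let $\sigma$ be the involution of $D$ induced by $\iota$. A theta characteristic identifies $\Pic^2C$ with $J$, and so gives a morphism $u:D\to A$ with $u\circ\sigma=-u$.

Recall from \cite{Mum71} that theta characteristics $\kappa$ correspond bijectively to the quadratic forms
$$Q_\kappa(y)=h^0(\kappa+y)+h^0(\kappa)\bmod2$$
on $J[2]$ that refine the Weil pairing. The parity of $\kappa$ is the Arf invariant of $Q_\kappa$.

\begin{lemma}\label{lem:construction}
If (\ref{eq:star}) holds, then $D$ is a smooth connected curve of genus $4$ and $E=D/\langle\sigma\rangle$ has genus $1$. The fixed points of $\sigma$ correspond naturally to the six odd quadratic forms on $\eta^\perp/\langle\eta\rangle$, and $u$ satisfies (\ref{eq:prym}).
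\end{lemma}

\begin{proof}
The divisor $\Theta\cong\Sym^2C$ is smooth. Its tangent hyperplane at $\xi$ corresponds to the unique canonical divisor containing $\xi$. Suppose that $\Theta$ and $\Theta+\eta$ are tangent at $\xi$. Then the effective divisors $\xi$ and $\xi'\sim\xi+\eta$ lie in the same canonical divisor. They have no common point, because $\eta$ is not a difference of two points. So $\xi+\xi'$ is canonical, which contradicts (\ref{eq:star}). Thus $Z$ is smooth. It is connected, being an intersection of two ample divisors in a threefold. Its canonical degree is $2\Theta^3=12$, so it has genus $7$. As $t$ acts freely, $D$ has genus $4$.

By (\ref{eq:star}), the involution $t\iota$ has no fixed point on $Z$. So the fixed points of $\sigma$ are the pairs $\{\kappa,\kappa+\eta\}$ of effective theta characteristics. On $C$, a theta characteristic is effective if and only if it is odd. Both $\kappa$ and $\kappa+\eta$ are odd exactly when $Q_\kappa$ is odd and $Q_\kappa(\eta)=0$. Restricting $Q_\kappa$ to $\eta^\perp$ identifies these pairs with the odd forms on $\eta^\perp/\langle\eta\rangle$. There are six of them, so $E$ has genus $1$ by the Hurwitz formula.

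The image of $u^*$ lies in $H^1(D,R)^{\sigma=-1}$, which is free of rank $6$. For $y,y'\in H^1(A,R)=H^1(J,R)$, Poincar\'e's formula gives
$$\int_Du^*y\cup u^*y'=\frac12\int_J[\Theta]^2\cup y\cup y'=\int_Cy\cup y' .$$
This pairing is perfect. So $u^*$ is split injective, and (\ref{eq:prym}) follows by comparing ranks.
\end{proof}

\begin{definition}
A pair $(C,\eta)$, consisting of a smooth curve of genus $3$ and a point of order $2$ on its Jacobian, is \emph{general} if, over an algebraic closure, $C$ is not hyperelliptic, (\ref{eq:star}) holds, and the twenty points $b_I$ attached to $D\to E$ are distinct.
\end{definition}

This is an open condition in families. Indeed, the first two conditions are open. Where they hold, $Z$, $D$ and $E$ are smooth over the base and the branch divisor is \'etale over the base, so the third condition is open as well.

\begin{lemma}\label{lem:general}
Suppose that $C$ is a smooth curve of genus $3$ over a field $K$ of characteristic $p$, and that the image of $G_K$ in $\GL(J[4])$ contains $\Sp_6(\Z/4)$. Then $(C,\eta)$ is general for every $\eta$ of order $2$. Moreover, the stabilizer of $\eta$ in $G_K$ induces every permutation of $p_1,\dots,p_6$.
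\end{lemma}

\begin{proof}
If $C$ were hyperelliptic, $G_K$ would act on $J[2]$ through a subgroup of $S_8$. This is impossible, since $8!<|\Sp_6(\F_2)|=1451520$.

Suppose that $\xi\in\Theta$ and $2\xi=\omega_C+\eta$. Write $\xi=\kappa+x$, where $\kappa$ is a theta characteristic and $2x=\eta$. The kernel of $\Sp_6(\Z/4)\to\Sp_6(\F_2)$ consists of the elements $1+2a$, where $a$ is an endomorphism of $J[2]$ such that $\langle a\,\cdot,\cdot\rangle$ is symmetric. A Galois element acting as $1+2a$ fixes $\kappa$ and sends $x$ to $x+a\eta$. Every element of $J[2]$ has the form $a\eta$. Hence $\xi+J[2]\subset\Theta$, and the linear system $|\omega_C+\eta|$ has $64$ members that are twice an effective divisor. This linear system is a pencil of degree $4$. It has no base point, because $\eta$ is not a difference of two points. It therefore defines a separable map to $\P^1$ whose ramification divisor has degree $12$. Each of the $64$ members contributes at least $2$ to this degree, a contradiction. So (\ref{eq:star}) holds.

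The stabilizer of $\eta$ in $\Sp_6(\F_2)$ surjects onto $\Sp(\eta^\perp/\langle\eta\rangle)=\Sp_4(\F_2)$, which acts on the six odd forms as the full group $S_6$. This proves the last assertion. In particular, the set of linear equivalences among $p_1,\dots,p_6$ is stable under $S_6$.

Finally, suppose that $b_I=b_{I'}$ with $I\neq I'$. If $I$ and $I'$ meet, choose $i\in I-I'$ and $i'\notin I\cup I'$. Applying the transposition $(i\,i')$ and subtracting gives $p_i\sim p_{i'}$, which is false. If $I$ and $I'$ are disjoint, applying $(i\,i')$ with $i\in I$ and $i'\in I'$ gives $2p_i\sim2p_{i'}$. Then all six points differ from each other by $2$-torsion. This is impossible, since $\Pic^0E$ has only four $2$-torsion points.
\end{proof}

\section{Monodromy and Specialization}
To a general pair $(C,\eta)$ we attach $D$, $A$ and $u$ as in Section \ref{sec:bielliptic}, and then $U$, $V$ and $\tau_\Lambda$ as in Section \ref{sec:cube}. The choice of a theta characteristic changes $u$ by a translation, so it does not affect $\tau_\Lambda$.

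Fix an integer $n\geq3$ prime to $2p\ell$. Denote by $\M$ the moduli scheme over $k$ of curves of genus $3$ with a symplectic level $n$ structure. Deligne and Mumford \cite[\S5]{DM} proved, by comparison with characteristic zero, that these moduli schemes are irreducible for every level prime to $p$. Hence $\M$ is a smooth irreducible variety, and the monodromy of the universal Jacobian on its $r$-adic Tate module is $\Sp_6(\Z_r)$ for $r=2$ and $r=\ell$.

\subsection{The generic curve}
Let $K$ be the function field of $\M$, let $C/K$ be the generic curve, and let $\eta$ be a geometric point of order $2$ on its Jacobian $J$. The pair $(C,\eta)$ is general by Lemma \ref{lem:general}. Set $\bar\Pi=\pi_1(U_{\bar K})$.

\begin{lemma}\label{lem:irreducible}
For the generic curve, the representation $V_\Lambda$ of $\bar\Pi$ is irreducible.
\end{lemma}

\begin{proof}
The curve $U$ and the sheaf $\V$ are defined over $K(\eta)$. Let $V_1$ be an irreducible $\bar\Pi$-submodule of $V_\Lambda$, and let $V_1,\dots,V_r$ be its distinct conjugates under $\pi_1(U_{K(\eta)})$. Say that $I$ \emph{belongs} to $V_i$ if inertia at $b_I$ acts nontrivially on $V_i$. In that case $V_i$ contains the $(-1)$-eigenline of each reflection attached to $b_I$. Distinct irreducible submodules meet in zero, so $I$ belongs to at most one $V_i$. Some $I$ belongs to $V_1$, by Proposition \ref{prop:local system}(3). By the last assertion of Lemma \ref{lem:general}, we obtain a partition of the twenty subsets $I$ into $r$ blocks that are permuted transitively by $S_6$. In particular, $r$ divides $20$.

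The $V_i$ ramify at different points, so they are pairwise non-isomorphic and their sum is direct. This sum contains the $(-1)$-eigenlines of all the reflections. Its orthogonal complement is thus fixed by all inertia groups, and so it is zero. Hence $r\dim V_1=6$, and $r\leq2$. Since $A_6$ acts transitively on the subsets $I$, the case $r=2$ does not occur.
\end{proof}

\begin{lemma}\label{lem:kernel}
For the generic curve, $\tau_\Lambda$ is injective.
\end{lemma}

\begin{proof}
Set $K'=K(J[2])$. All theta characteristics are rational over $K'$, so $u$ and $\phi$ are defined over $K'$. Denote by $\G\subset\G'$ the images of $\bar\Pi$ and of $\pi_1(U_{K'})$ in the orthogonal group $\Or(V)$. Let
$$H_0\subset H^3(A_{\bar K},\Lambda(1))\cong{\textstyle\bigwedge^3}H^1(J_{\bar K},\Lambda)$$
be the kernel of $\tau_\Lambda$. The twist plays no role, since $K\supset k$. By Proposition \ref{prop:injective} and the inflation-restriction sequence, $c$ embeds $H_0$ equivariantly in $H^1(\G,V_\Lambda)$. The group $\pi_1(U_{K'})$ acts on $H^1(\G,V_\Lambda)$ through $\G'$. Therefore the image of $G_{K'}$ in $\GL(H_0)$ is a continuous quotient of $\G'$. Assume that $H_0\neq0$.

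Suppose that $\ell$ is odd. The only proper nontrivial normal subgroup of $\Sp_6(\F_\ell)$ is $\{\pm1\}$, and its index exceeds $|\Sp_6(\F_2)|=[K':K]$. So $G_{K'}$ still surjects onto $\Sp_6(\F_\ell)$. As $-1$ acts as $-1$ on $H_0$, the group $\Sp_6(\F_\ell)$ acts faithfully on $H_0$. It is thus a quotient of $\G'$. The kernel of $\Or(V)\to\Or(V_\Lambda)$ is a pro-$\ell$ group, and $\Sp_6(\F_\ell)$ has no nontrivial normal $\ell$-subgroup. Hence $\Sp_6(\F_\ell)$ is a subquotient of $\Or(V_\Lambda)$. But the Sylow $\ell$-subgroups of these groups have orders $\ell^9$ and $\ell^6$, respectively. This is a contradiction.

Suppose that $\ell=2$. Then $G_{K'}$ acts through an open subgroup of $\Sp_6(\Z_2)$, so $H_0$ is a representation of the algebraic group $\Sp_6$. It is again faithful. The image of $G_{K'}$ in $\GL(H_0)$ is therefore a $2$-adic Lie group of dimension $21$. But $\dim\G'\leq\dim\Or_6=15$, which is again a contradiction.
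\end{proof}

\subsection{General pairs over $\bar\F_p$}

\begin{proposition}\label{prop:specialization}
For every general pair $(C,\eta)$ over $k$, the representation $V_\Lambda$ of $\pi_1(U)$ is irreducible and $\tau_\Lambda$ is injective.
\end{proposition}

\begin{proof}
Choose a level structure on $C$, and let $\cO$ be the strict henselization of $\M$ at the resulting point. The point $\eta$ and the theta characteristics extend over $\cO$. Since generality is an open condition, the constructions of Sections \ref{sec:cube} and \ref{sec:bielliptic} can be carried out over $\cO$, compatibly with passage to the fibers. The curve $B_\cO$ is smooth and proper over $\cO$, and $U_\cO$ is the complement of twenty disjoint sections. The morphism $f$ is smooth over $U_\cO$, so $\V$ is lisse there.

By smooth and proper base change, $H=H^3(A_\cO,\Lambda(1))$ restricts isomorphically to the cohomology of each geometric fiber of $A_\cO$. Represent $c:H\to H^1(U_\cO,\V_\Lambda)$ by a cocycle with values in $\Hom(H,V_\Lambda)$. Together with the monodromy of $\V$, it defines a continuous homomorphism
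$$\psi:\pi_1(U_\cO)\to\Hom(H,V_\Lambda)\rtimes\GL(V).$$
For a geometric fiber of $U_\cO$, both assertions depend only on the image $\tilde\G$ of its fundamental group under $\psi$. This is clear for irreducibility. The map $\tau_\Lambda$ is injective if and only if the elements of $\tilde\G\cap\Hom(H,V_\Lambda)$ have no common kernel.

Each inertia group along the boundary acts on $V$ through a group of order $2$, and compact subgroups of $\Hom(H,V_\Lambda)$ are pro-$\ell$. Since $p\nmid2\ell$, the homomorphism $\psi$ factors through the tame fundamental group of $U_\cO$. By the specialization theorem \cite[Expos\'e XIII, \S2]{SGA1}, the fundamental groups of the special fiber and of the geometric generic fiber both surject onto this group. So the two fibers have the same image $\tilde\G$, and the proposition follows from Lemmas \ref{lem:irreducible} and \ref{lem:kernel}.
\end{proof}

\section{Hecke Orbits}
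Fix an integer $n\geq3$ prime to $2p$. Denote by $\A_{3,n}$ the moduli scheme over $k$ of principally polarized abelian threefolds with a symplectic level $n$ structure. The \emph{$2$-adic Hecke orbit} of a point is its orbit under the Hecke correspondences coming from $\Sp_6(\Q_2)$. The abelian threefolds in one orbit are related by isogenies of $2$-power degree. We use the following case of a theorem of Chai.

\begin{theorem}[{\cite[Props.~4.1 and 4.4]{Chai}}]\label{thm:chai}
Suppose that $x\in\A_{3,n}(k)$ is not supersingular. Let $W$ be the smooth locus of the Zariski closure of its $2$-adic Hecke orbit. Then $W$ is irreducible, and the image of $\pi_1(W)$ acting on the $2$-adic Tate module of the universal abelian scheme is $\Sp_6(\Z_2)$.
\end{theorem}

\begin{proposition}\label{prop:hecke}
Let $J_0$ be a principally polarized abelian threefold over $k$ that is not supersingular. There is a general pair $(C,\eta)$ over $k$ such that $J_0$ is related to the Jacobian of $C$ by an isogeny of $2$-power degree.
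\end{proposition}

\begin{proof}
Choose a level structure on $J_0$, and let $W$ be as in Theorem \ref{thm:chai}. Let $K$ be the perfect closure of $k(W)$, and let $J_1/K$ be the generic fiber of the universal abelian scheme. Since $W$ is normal, $G_K$ surjects onto $\Sp_6(\Z_2)$. Open subgroups of this group act irreducibly on $\Q_2^6$, so $J_1$ is geometrically simple. By the theorem of Oort and Ueno \cite{OU}, it is geometrically the Jacobian of a smooth curve of genus $3$. By the precise form of the Torelli theorem \cite{Serre}, this curve has a model $C_1$ over $K$ whose Jacobian is $J_1$ or a quadratic twist of $J_1$. The image of $G_K$ on the $2$-adic Tate module of the Jacobian of $C_1$ therefore has index at most $2$ in $\Sp_6(\Z_2)$. It is the whole group, because the dense subgroup $\Sp_6(\Z)$ is perfect.

By Lemma \ref{lem:general}, the pair $(C_1,\eta_1)$ is general for any geometric point $\eta_1$ of order $2$. This pair, and an isomorphism of its Jacobian with $J_1$, are defined over a finite extension of $k(W)$. They spread out over an irreducible variety $W'$ that dominates $W$. After shrinking $W'$, all fibers are general. The image of $W'$ contains a dense open subset of $W$, and so it contains a point of the Hecke orbit of $J_0$. The fiber at a $k$-point of $W'$ above it is the required pair.
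\end{proof}

\section{The Proofs of Theorems 1 and 2}

\begin{proposition}\label{prop:main}
Every abelian threefold $A$ over $k$ has property $(P_m)$ for some $m$. If $\ell$ is odd and $A$ has a polarization of degree $d^2$, one can take for $m$ the $\ell$-adic valuation of $d$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:isogeny}(2), we may assume that $A$ is not supersingular. A polarization of degree $d^2$ gives an isogeny of degree $d$ from $A$ to a principally polarized threefold \cite[\S23]{Mum70}. By Proposition \ref{prop:hecke}, the latter is related by an isogeny of $2$-power degree to $J/\langle\eta\rangle$, where $J$ is the Jacobian of $C$ and $(C,\eta)$ is general. By Lemma \ref{lem:isogeny}(1), it suffices to show that $J/\langle\eta\rangle$ has $(P_0)$ when $\ell$ is odd, and $(P_m)$ for some $m$ when $\ell=2$.

Choose a finite field over which $C$, $\eta$ and a theta characteristic are defined. We apply Proposition \ref{prop:criterion} to the family $f^{-1}(U)\to U$, the morphism $\phi$ and the projection $\beta$ of Section \ref{sec:cube}. When $\ell=2$, we first choose a lisse $\Z_2$-lattice in $\V$ and multiply $\beta$ by a power of $2$, so that it comes from a morphism in $D^b_c(U,\Z_2)$. Hypothesis (1) holds by Proposition \ref{prop:local system}, since a reflection has determinant $-1$. Hypothesis (2) is Proposition \ref{prop:tate}. Hypotheses (3) and (4) are Proposition \ref{prop:specialization}.
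\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
Choose a model of $A$ over a finite field, and let $A_F$ run over its base changes to finite extensions. Set $T=H^3(A,\Zl(2))$. Frobenius does not have the eigenvalue $1$ on $T\otimes\Ql$, by weights. So $H^1(F,T)=(T\otimes\QZ)^{G_F}$, and the direct limit of the sequences (\ref{eq:HS}) is
$$0\to H^3(A,\QZ(2))\to\varinjlim_FH^4(A_F,\Zl(2))\to\bigcup_FH^4(A,\Zl(2))^{G_F}\to0 .$$
By Proposition \ref{prop:kahn}, the group $\CH^2(A)\otimes\Zl$ embeds in the middle term with cokernel $H^3_\nr(A,\QZ(2))$.

Let $m$ be as in Proposition \ref{prop:main}. For every $F$, the subgroup $\ell^mH^1(F,T)$ is orthogonal to all null classes on $A_F$. By duality, it consists of algebraic classes. As $m$ does not depend on $F$, the image of $\CH^2(A)\otimes\Zl$ contains $\ell^mH^3(A,\QZ(2))$. This is all of $H^3(A,\QZ(2))$, since that group is divisible. Its preimage in $\CH^2(A)\otimes\Zl$ is a torsion group, so it consists of torsion cycles, and these are homologically trivial. Hence the Abel--Jacobi map is bijective.

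Totaro's integral Tate conjecture for abelian threefolds \cite[Thm.~7.1]{Tot21} states that $\CH^2(A)\otimes\Zl$ surjects onto the right-hand term. So it surjects onto the middle term, and $H^3_\nr(A,\QZ(2))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Denote the ground field by $F$ and the dual abelian variety by $A'$. We first recall why $\CH^2(A)\otimes\Zl$ surjects onto $H^4(\bar A,\Zl(2))^{G_F}$ for odd $\ell$. The cohomological Fourier transform \cite{Bea} restricts to a Galois equivariant isomorphism
$$H^2(\bar A',\Zl(1))\to H^4(\bar A,\Zl(2)).$$
The invariants in the source are spanned by the classes of line bundles $L$ on $A'$. By the Grothendieck--Riemann--Roch theorem, the transform of $c_1(L)$ is the class $\mathrm{ch}_2=\frac12(c_1^2-2c_2)$ of the Fourier--Mukai transform of $L$. This class is algebraic, because $\ell$ is odd.

Now let $\alpha$ be a null class on $A$. By Proposition \ref{prop:main}, we have $d\bar\alpha=0$. So $d\alpha$, viewed as a character of $H^4(A,\Zl(2))$, factors through $H^4(\bar A,\Zl(2))^{G_F}$. It vanishes on algebraic classes, and therefore it is zero. The group of null classes is dual to the cokernel of the cycle map, so this cokernel is killed by $d$. Both assertions now follow from Proposition \ref{prop:kahn}.
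\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The proof of Theorem \ref{thm:closure} exhibits $\CH^2(A)\otimes\Zl$ as an extension of the module of Tate classes in $H^4(A,\Zl(2))$ by $(\QZ)^{20}$. That module is free of rank $\rho$, by Tate's theorem and hard Lefschetz. This gives (1).

A class in $H^3(A,\mu_{\ell^n}^{\otimes2})$ restricts to an unramified class of the function field $k(A)$. By the Merkurjev--Suslin theorem, $H^3(k(A),\mu_{\ell^n}^{\otimes2})$ embeds in $H^3(k(A),\QZ(2))$. So the restriction is zero by Theorem \ref{thm:closure}. This gives (2).

The group $\Griff^2(A)\otimes\Zl$ is a quotient of $\CH^2_{\hom}(A)\otimes\Zl$, and so it is divisible. Let $H'\subset H^3(A,\Ql(2))$ be spanned by the images of the groups $H^1(C,\Ql(1))$ under correspondences from smooth projective curves $C$. The Abel--Jacobi map takes algebraically trivial cycles into the image of $H'$ in $H^3(A,\QZ(2))$. Hence $\Griff^2(A)\otimes\Zl$ has corank at least $20-\dim H'$. Finitely many correspondences span $H'$, and we may define them over a field with $Q$ elements. The eigenvalues of Frobenius on $H'(-2)\subset H^3(A,\Ql)$ are then algebraic integers divisible by $Q$. If the $p$-rank of $A$ is at least $2$, the three smallest slopes of $H^1(A,\Ql)$ have sum at most $1/2$. So some eigenvalue on $H^3(A,\Ql)$ is not divisible by $Q$, and $\dim H'<20$. This gives (3).
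\end{proof}

\begin{remark}
Let $S$ be a principally polarized abelian surface and $E$ an elliptic curve over a finite field $F$ of characteristic $p$. Theorem \ref{thm:finite} applies to $S\times E$. By \cite[Prop.~3.2]{CT}, Colliot-Th\'el\`ene's local-global conjecture for zero-cycles \cite[Conj.~2.2]{CT} holds for $S$ over the global field $F(E)$ at every odd prime $\ell\neq p$. Scavia and Suzuki \cite{SS} made this deduction in the case where $E$ is the Fermat cubic and $S=E\times E$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ASD} M.~Artin and H.~P.~F.~Swinnerton-Dyer, \emph{The Shafarevich--Tate conjecture for pencils of elliptic curves on K3 surfaces}, Invent. Math. 20 (1973), 249--266.

\bibitem{BCV} F.~Bardelli, C.~Ciliberto and A.~Verra, \emph{Curves of minimal genus on a general abelian variety}, Compositio Math. 96 (1995), 115--147.

\bibitem{Bea} A.~Beauville, \emph{Quelques remarques sur la transformation de Fourier dans l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Lecture Notes in Math. 1016, Springer, 1983, 238--260.

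\bibitem{BE} S.~Bloch and H.~Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. 304 (1996), 303--314.

\bibitem{Chai} C.-L.~Chai, \emph{Monodromy of Hecke-invariant subvarieties}, Pure Appl. Math. Q. 1 (2005), 291--303.

\bibitem{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Conjectures de type local-global sur l'image des groupes de Chow dans la cohomologie \'etale}, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999, 1--12.

\bibitem{CTK} J.-L.~Colliot-Th\'el\`ene and B.~Kahn, \emph{Cycles de codimension $2$ et $H^3$ non ramifi\'e pour les vari\'et\'es sur les corps finis}, J. K-Theory 11 (2013), 1--53.

\bibitem{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 II), Lecture Notes in Math. 340, Springer, 1973.

\bibitem{DM} P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969), 75--109.

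\bibitem{GJ} B.~B.~Gordon and K.~Joshi, \emph{Griffiths groups of supersingular abelian varieties}, Canad. Math. Bull. 45 (2002), 213--219.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Kahn} B.~Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ecole Norm. Sup. (4) 36 (2003), 977--1002.

\bibitem{MP} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015), 625--668.

\bibitem{Mum70} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem{Mum71} D.~Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. (4) 4 (1971), 181--192.

\bibitem{OU} F.~Oort and K.~Ueno, \emph{Principally polarized abelian varieties of dimension two or three are Jacobian varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 20 (1973), 377--381.

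\bibitem{PS} R.~Parimala and V.~Suresh, \emph{Degree 3 cohomology of function fields of surfaces}, Int. Math. Res. Not. (2016), 4341--4374.

\bibitem{SS} F.~Scavia and F.~Suzuki, \emph{Vanishing of degree $3$ unramified cohomology over finite fields}, preprint, 2026, arXiv:2609.36188.

\bibitem{Sch95} C.~Schoen, \emph{On the computation of the cycle class map for nullhomologous cycles over the algebraic closure of a finite field}, Ann. Sci. \'Ecole Norm. Sup. (4) 28 (1995), 1--50.

\bibitem{Sch99} C.~Schoen, \emph{On the image of the $l$-adic Abel--Jacobi map for a variety over the algebraic closure of a finite field}, J. Amer. Math. Soc. 12 (1999), 795--838.

\bibitem{Serre} J.-P.~Serre, Appendix to K.~Lauter, \emph{Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields}, J. Algebraic Geom. 10 (2001), 19--36.

\bibitem{Tate} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966), 134--144.

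\bibitem{Tian} Z.~Tian, \emph{Local-global principle and integral Tate conjecture for certain varieties}, J. Amer. Math. Soc. 38 (2025).

\bibitem{Tot16} B.~Totaro, \emph{Complex varieties with infinite Chow groups modulo $2$}, Ann. of Math. (2) 183 (2016), 363--375.

\bibitem{Tot21} B.~Totaro, \emph{The integral Hodge conjecture for $3$-folds of Kodaira dimension zero}, J. Inst. Math. Jussieu 20 (2021), 1697--1717.

\end{thebibliography}

\end{document}
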